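\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{challenge}[theorem]{Challenge}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\renewcommand{\labelenumi}{(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\dd}{\mathsf d}
\newcommand{\m}{\mathfrak m}
\newcommand{\F}{\mathcal F}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\CD}{\mathrm{CD}}
\newcommand{\DD}{\Delta\!\!\!\!\Delta}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
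\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\result}[1]{\begin{itemize}\item[$\blacktriangleright$]\emph{#1}\end{itemize}}

\title{Antipodal spaces:\\ the Blaschke theorem under synthetic Ricci bounds\\ and the volume growth of the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
An $\RCD(K,N)$ space in which every point has an antipode is shown to be a round sphere, whatever the values of $K$ and $N$. Consequently, the volume growth of balls determines the sphere among all such spaces, and it does so stably. In particular, Sturm's volume growth conjecture holds in every dimension for the models of positive curvature. The characterization remains valid for smooth reversible Finsler metrics and fails for $\CD(0,n)$ spaces.
\end{abstract}

\section*{Introduction and the Results in Brief}

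\noindent{\bf I.}
A metric measure space is \emph{balanced} if the volume of a ball depends only on its radius. In \cite{St12}, Sturm assigns to each balanced model a functional $\F$ on the space of metric measure spaces, whose gradient flow is meant to drive spaces towards the model. The zeros of $\F$ are the spaces with the same volume growth as the model. So one has to ask whether the volume growth determines the model.

For the sphere, Sturm obtains this after adding a second functional which enforces the sharp Alexandrov curvature bound \cite[Theorem 8.21]{St12}. His Conjecture 8.12\,(II) predicts that no curvature hypothesis is needed for manifolds: a complete Riemannian manifold whose balls all have the same volume as in the simply connected space form of curvature $\kappa$ should be that space form. This is a global version of a conjecture of Gray and Vanhecke \cite{GV79}. It is verified in \cite{St12} in dimension at most $3$, for Einstein and conformally flat metrics, and under a sharp one-sided Ricci bound. We treat all models of finite volume.
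\result{The conjecture holds for $\kappa>0$ in every dimension. More generally, the only $\RCD(K,N)$ space with the volume growth of $\Sp^n$ is $\Sp^n$, for arbitrary $K\in\R$ and $N<\infty$.}

\noindent{\bf II.}
Call $x'$ an \emph{antipode} of $x$ if $\dd(x,y)+\dd(y,x')$ equals the diameter for all $y$. An elementary argument shows that spherical volume growth gives every point an antipode. Smooth manifolds with this property are the Wiedersehen manifolds, and they are round by the solution of the Blaschke conjecture for spheres, due to Green, Berger, Kazdan, Weinstein and Yang \cite{Gre63,Bes78,Wei74,Yan80}. This already settles the smooth case of {\bf I}. Our main result extends that classical theorem to synthetic Ricci bounds, with no non-collapsing assumption and no assumption on the volume growth.
\result{Every $\RCD(K,N)$ space in which each point has an antipode is isometric to a round sphere (Theorem \ref{main}).}

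\noindent{\bf III.}
Since the class of $\RCD(K,N)$ spaces is compact, rigidity in it yields sphere theorems for smooth manifolds which do not follow from the smooth Blaschke theorem.
\result{Under an arbitrary lower Ricci bound, a space with approximate antipodes is Gromov--Hausdorff close to a round sphere. An $n$-manifold on which $\F$ is small is close to $\Sp^n$ and diffeomorphic to it (Theorem \ref{stable}).}
For comparison, Colding's radius sphere theorem \cite{Col96} assumes the sharp bound $\Ric\ge n-1$, and Petersen's theorem on small excess \cite{Pet91} assumes in addition a lower bound on the injectivity radius.

\medskip
\noindent{\bf IV.}
Normed spaces show that Euclidean volume growth does not characterize $\R^n$ among Finsler manifolds. The sphere behaves differently, but only as long as the Finsler metric is smooth.
\result{The volume growth determines $\Sp^n$ among smooth reversible Finsler manifolds. For $n\ge3$ it does not determine $\Sp^n$ among geodesic spaces, and for odd $n\ge3$ not even among $\CD(0,n)$ spaces (Theorems \ref{finsler} and \ref{example}).}

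\noindent{\bf V.}
As in the smooth case, the proof of the main theorem plays a sharp lower volume bound against a topological computation of the volume. We start from the recent regularity theorem of Honda and Zhang \cite{HZ26}, which provides a Riemannian metric of class $W^{1,p}$. At this regularity the curvature is only a distribution, so the Jacobi equation is unavailable, and the geodesic equation does not by itself define a flow. We therefore work with the distance function alone. Its mixed second derivatives yield the Liouville measure and a Ptolemy inequality for Jacobians, which takes the place of the Berger--Kazdan inequality. They also make the exponential map a Sobolev homeomorphism, and this suffices for Weinstein's volume formula.

\medskip
\noindent{\bf VI.}
The paper falls short of the full conjecture. The cases $\kappa\le0$ and the local conjecture of Gray and Vanhecke remain open. Our argument depends on antipodes and gives no information on them.

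\section{Antipodal Spaces}

\subsection{Volume Growth and Antipodes}

An \emph{mm-space} $(X,\dd,\m)$ is a complete separable metric space with more than one point, together with a Borel probability measure of full support. It is \emph{balanced} if $v_r=\m(B_r(x))$ does not depend on $x$. The function $r\mapsto v_r$ is then its \emph{volume growth}. The unit sphere $\Sp^n$ carries its intrinsic distance and its normalized volume. We write $|\Sp^n|$ for its Riemannian volume and $\omega_n$ for the volume of the unit ball of $\R^n$.

\begin{definition}
A metric space of finite diameter $D$ is \emph{antipodal} if for each point $x$ there is a point $\sigma x$ such that
\[
\dd(x,y)+\dd(y,\sigma x)=D\qquad\text{for all }y.
\]
\end{definition}

The point $\sigma x$ is the only point at distance $D$ from $x$, and $\sigma$ is an isometric involution.

\begin{lemma}\label{balanced}
Let $(X,\dd,\m)$ be a balanced mm-space.
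\begin{enumerate}
\item $X$ is compact and $\iint\dd\,d\m\,d\m\ge\frac12\diam X$. If equality holds, then $X$ is antipodal. Equality holds whenever $X$ has the volume growth of a sphere.
\item $\m$ is the only probability measure for which $(X,\dd)$ is balanced.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) All balls of a given radius have the same positive measure, so $X$ is totally bounded, hence compact. The law of $\dd(x,\cdot)$ does not depend on $x$. Therefore every $x$ has a point $x'$ at distance $D=\diam X$, and
\[
2\iint\dd\,d\m\,d\m-D=\int\big(\dd(x,y)+\dd(y,x')-D\big)\,d\m(y).
\]
The integrand is continuous and nonnegative, which gives the first two claims. On a sphere the law of the distance is symmetric about $D/2$.

(ii) Let $\m'$ be a second such measure, with growth $v'$, and let $\phi$ be continuous. The integral of $\phi(x)1_{\{\dd(x,y)<r\}}$ against $d\m(x)\,d\m'(y)$ equals $v'_r\int\phi\,d\m$. It also equals $v_r\big(\int\phi\,d\m'+o(1)\big)$ as $r\to0$. The choice $\phi=1$ gives $v=v'$, and then $\m=\m'$.
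\end{proof}

\begin{remarks}
\begin{itemize}
\item Herman and Pakianathan \cite{HP14} proved (i) for homogeneous spaces and showed that spheres are the only antipodal homogeneous Riemannian manifolds. Kokkendorff \cite{Kok08} characterized the sphere by its mean distance under the bound $\Ric\ge n-1$. Part (ii) is the well-known uniqueness of uniformly distributed measures.
\item M\'emoli and Needham \cite{MN18} ask whether the law of $\dd$ under $\m\otimes\m$ already determines the sphere among manifolds. They prove this for surfaces and under curvature assumptions. That hypothesis is weaker than ours.
\item The full Blaschke conjecture for smooth manifolds is the subject of the recent preprint \cite{OAI26}. We do not use it.
\end{itemize}
\end{remarks}

\subsection{Great Circles and Regularity}

From here to the end of Section 4, $(X,\dd,\m)$ is an antipodal $\RCD(K,N)$ space of diameter $\pi$, with $N<\infty$. We write $\rho$ for the distance regarded as a function on $X\times X$, and put
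\[
\Omega=\{0<\rho<\pi\}\subset X\times X.
\]
A \emph{great circle} is a curve $\gamma:\R\to X$ with $\dd(\gamma_s,\gamma_t)=|s-t|$ whenever $|s-t|\le\pi$. It satisfies $\gamma_{t+\pi}=\sigma\gamma_t$. The great circles form a compact space $\Gamma$, on which $\R/2\pi\Z$ acts freely by shifting the parameter.

\begin{lemma}\label{circles}
The map $\Gamma\times(0,\pi)\to\Omega$, $(\gamma,r)\mapsto(\gamma_0,\gamma_r)$, is a homeomorphism.
\end{lemma}

\begin{proof}
Let $(x,y)\in\Omega$. Any segment from $x$ to $y$, followed by any segment from $y$ to $\sigma x$, is a segment $\gamma$ of length $\pi$. The rule $\gamma_{t+\pi}=\sigma\gamma_t$ extends it to a great circle. Geodesics in $\RCD(K,N)$ spaces do not branch \cite{Den25}, so both segments are unique. Thus the map is a proper continuous bijection.
\end{proof}

In particular, the only cut point of $x$ is $\sigma x$, and the injectivity radius is $\pi$. We abbreviate ``$W^{k,p}_{\rm loc}$ for every $p<\infty$'' by $W^{k,\infty-}$, and use $L^{\infty-}$ in the same sense. We need three results from the theory of $\RCD$ spaces.

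\begin{description}
\item[Regularity \textnormal{\cite[Theorem 1.1]{HZ26}.}] A compact $\RCD(K,N)$ space of positive injectivity radius is a closed smooth manifold of some dimension $n\le N$. Its distance is induced by a Riemannian metric $g$, and $\m=e^f\vol$, where $\vol$ is the Riemannian volume. Both $g$ and $f$ are of class $W^{1,\infty-}$. In particular they are H\"older continuous with every exponent less than $1$.

\item[Needles \textnormal{\cite{CM17,CM20}.}] Fix $x$. Then $\m$ disintegrates along the transport rays of $\dd(x,\cdot)$, which here are the half circles from $x$ to $\sigma x$:
\[
\int\phi\,d\m=\int\!\!\int_0^\pi\phi(\gamma_t)\,e^{\ell_\gamma(t)}\,dt\,dq_x(\gamma).
\]
Here $q_x$ is a probability measure on $\{\gamma\in\Gamma:\gamma_0=x\}$, each $e^{\ell_\gamma}$ is a positive probability density on $(0,\pi)$, and $\ell=\ell_\gamma$ satisfies $\ell''\le-K-(\ell')^2/(N-1)$ in the sense of distributions.

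\item[Bochner inequality \textnormal{\cite[Theorem 3.3.8]{Gig18}.}] Let $u$ be Lipschitz with $\Delta u\in L^\infty$. Let $\phi\ge0$ be Lipschitz and supported in an open set on which $|\nabla u|=1$. Then
\begin{equation}\label{bochner}
\int\phi\,\big(|\Hess u|^2+K\big)\,d\m\le\int\Delta u\,\big(\langle\nabla u,\nabla\phi\rangle+\phi\,\Delta u\big)\,d\m .
\end{equation}
(The cited theorem concerns test functions. Apply it to the heat flow of $u$ and let the time tend to $0$.)
\end{description}

Here $\Delta=\Delta_g+\langle\nabla f,\nabla\cdot\rangle$. If $n=1$, then $X$ is a circle, so \emph{we assume $n\ge2$}. By Lemma \ref{circles}, $X\setminus\{\sigma x\}$ contracts to $x$. Hence $X$ has the integral homology of $\Sp^n$ and is orientable.

We use freely that continuous $W^{1,\infty-}$ maps are differentiable almost everywhere and obey the area and degree formulas. Likewise, forms which lie in $L^{\infty-}$ together with their exterior derivatives obey the rules of Leibniz and Stokes. The letters $c,C$ denote positive constants depending on $X$.

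\section{The Distance Function}

\subsection{Second Derivatives}

\begin{lemma}\label{laplace}
The function $\rho$ belongs to $W^{2,\infty-}(\Omega)$. For every $x$, the function $u=\dd(x,\cdot)$ satisfies $\Delta u(\gamma_t)=\ell_\gamma'(t)$, and for $q_x$-a.e.\ $\gamma$
\begin{equation}\label{comparison}
-\frac C{\pi-t}\le\ell_\gamma'(t)\le\frac{n-1}t+\frac C{\sqrt t}\qquad(0<t<\pi).
\end{equation}
\end{lemma}

\begin{proof}
The Riccati inequality for $\ell$ gives $-C/(\pi-t)\le\ell'\le C/t$. Let $A=X\setminus\{x,\sigma x\}$. For $\phi\in C_c^\infty(A)$ we have $\langle\nabla u,\nabla\phi\rangle(\gamma_t)=\partial_t\phi(\gamma_t)$ almost everywhere. Integration by parts along the needles yields $\Delta u=\ell'$ on $A$. By symmetry and Fubini's theorem, $(\Delta_x+\Delta_y)\rho$ is locally bounded on $\Omega$. The coefficients of these operators are in $W^{1,\infty-}$. Elliptic regularity therefore gives $u\in W^{2,\infty-}(A)$ and $\rho\in W^{2,\infty-}(\Omega)$.

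It remains to improve the upper bound. Almost everywhere, $\Hess u$ is given by the usual coordinate formula. It annihilates $\nabla u$, and its trace is $\Delta u-\langle\nabla f,\nabla u\rangle$. Approximation of $f$ in $W^{1,2}$ shows that $f$ is locally absolutely continuous along almost every needle, with derivative $f'=\langle\nabla f,\nabla u\rangle$. Hence
\[
|\Hess u|^2\ge\frac{(\ell'-f')^2}{n-1}.
\]

Apply \eqref{bochner} to $\chi\circ u$, where $\chi$ is smooth, constant near $0$ and $\pi$, and equal to the identity on a large subinterval. Along each needle the right-hand side is $\int(\phi e^\ell)'\ell'\,dt=-\int\phi\,e^\ell\,d(\ell')$. On compact subintervals, $e^\ell$ and the total variation of $\ell'$ are bounded uniformly in $\gamma$. So \eqref{bochner} is an inequality between Radon measures on $A$, and we may restrict it to Borel families of needles. Thus on almost every needle
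\[
\ell''\le-K-\frac{(\ell'-f')^2}{n-1}.
\]

We conclude as in the comparison argument of Wei and Wylie \cite{WW09}. With $y=\ell'-f'$,
\[
(t^2\ell')'\le 2tf'+2ty-\frac{t^2y^2}{n-1}-Kt^2\le2tf'+(n-1)-Kt^2 .
\]
Since $t^2\ell'\to0$ as $t\to0$, integration gives
\[
t^2\ell'(t)\le(n-1)t+2\int_0^t\big(f(\gamma_t)-f(\gamma_s)\big)\,ds+Ct^3.
\]
The integral is $O(t^{3/2})$ by the H\"older continuity of $f$.
\end{proof}

In particular $\rho\in C^1(\Omega)$. Great circles are therefore $C^1$ curves, with
\begin{equation}\label{velocity}
\dot\gamma_s=-\nabla_x\rho(\gamma_s,\gamma_t),\qquad\dot\gamma_t=\nabla_y\rho(\gamma_s,\gamma_t)\qquad(0<t-s<\pi).
\end{equation}
Suppose that $d\rho$ is differentiable at $(x,y)\in\Omega$, and put $B_{xy}=-\partial_x\partial_y\rho$. This is a bilinear form on $T_xX\times T_yX$. Differentiating $|\nabla_x\rho|=1$ in $y$ and $|\nabla_y\rho|=1$ in $x$, we see that it annihilates $\dot\gamma$ in each argument. We regard it as a form on the two normal spaces of $\gamma$ and take determinants in orthonormal bases.

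Define
\[
\Psi:\Omega\to Q:=\{(x,\xi)\in T^*X:0<|\xi|<\pi\},\qquad\Psi(x,y)=(x,-\rho\,d_x\rho).
\]
This is a proper map of class $W^{1,\infty-}$. Its absolute Jacobian with respect to $\vol^2=\vol\otimes\vol$ and the symplectic volume $dx\,d\xi$ is
\[
j=\big|\det\partial_x\partial_y(\rho^2/2)\big|=\rho^{n-1}|\det B|.
\]

\begin{lemma}\label{blowup}
The map $\Psi$ is onto. For every $p<\infty$,
\[
\int_{\{r\le\rho\le2r\}}|j-1|^p\,d\vol^2=o(r^n)\qquad\text{as }r\to0.
\]
\end{lemma}

\begin{proof}
Let $x_i\to x_0$ and $r_i\to0$. Work in a chart in which $g(x_0)$ is Euclidean, and magnify it by $1/r_i$ about $x_i$. The rescaled metrics and the functions $f$ converge locally uniformly to constants, and their derivatives tend to $0$ in every $L^p_{\rm loc}$. The rescaled distances $\rho_i$ converge locally uniformly to $\rho_\infty=|x-y|$.

Let $L_i$ be the rescaled version of $\Delta_x+\Delta_y$. Off the diagonal, $L_i\rho_i$ converges in distributions to $2(n-1)/\rho_\infty$. By \eqref{comparison} it is locally bounded, and it is at most $2(n-1)/\rho_\infty+o(1)$. It therefore converges in $L^1_{\rm loc}$, and hence in every $L^p_{\rm loc}$. So $L_i(\rho_i-\rho_\infty)\to0$ in $L^p_{\rm loc}$. The interior $W^{2,p}$ estimate now gives $\rho_i\to\rho_\infty$ in $W^{2,p}_{\rm loc}$ off the diagonal, for all $p$.

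The sequences $x_i$ and $r_i$ were arbitrary. Covering $X$ by $O(r^{-n})$ balls of radius $r$, we obtain the integral estimate. The convergence also holds in $C^1_{\rm loc}$, so the initial velocities of great circles at $x_0$ are dense in the unit sphere. They form a closed set because $\Gamma$ is compact. Hence $\Psi$ is onto.
\end{proof}

\subsection{Exponential Map and Liouville Measure}

\begin{proposition}\label{homeo}
We have $j\ge c>0$ almost everywhere, and the Jacobian of $\Psi$ has constant sign. Moreover, $\Psi$ is a homeomorphism and $\Psi^{-1}\in W^{1,\infty-}(Q)$.
\end{proposition}

\begin{proof}
By \eqref{velocity}, the number $\mathcal N(x,\xi)\ge1$ of preimages of $(x,\xi)$ depends only on $x$ and $\xi/|\xi|$. The area formula and Lemma \ref{blowup} give
\[
\int_{\{r\le|\xi|\le2r\}}\mathcal N\,dx\,d\xi=\vol^2\{r\le\rho\le2r\}+o(r^n)=\int_{\{r\le|\xi|\le2r\}}dx\,d\xi+o(r^n).
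\]
Thus $\mathcal N=1$ almost everywhere.

For a Borel set $E\subset\Omega$ and $0<t<1$, let $E_t=\{(\gamma_0,\gamma_{tr}):(\gamma_0,\gamma_r)\in E\}$. From \eqref{comparison} we get $e^{\ell(tr)}\ge c\,t^{n-1}e^{\ell(r)}$. Since $f$ is bounded, it follows that $\vol^2(E_t)\ge c\,t^n\vol^2(E)$. On the other hand $\Psi(E_t)=t\Psi(E)$. Summing Lemma \ref{blowup} over dyadic scales, we find
\[
t^n\int_Ej\,d\vol^2=\int_{E_t}j\,d\vol^2=\vol^2(E_t)+o(t^n)\qquad(t\to0).
\]
So $\int_Ej\,d\vol^2\ge c\vol^2(E)$ for all $E$, that is, $j\ge c$.

The manifold $Q$ is connected, so $\Psi$ has a degree. For almost every value, the degree is the sign of the Jacobian at the unique preimage. Since $j>0$, this sign is the same almost everywhere on $\Omega$.

The distortion $|D\Psi|^{2n}/j$ lies in $L^{\infty-}$. A nonconstant $W^{1,2n}_{\rm loc}$ map in dimension $2n$ with nonnegative Jacobian and distortion in $L^p_{\rm loc}$ for some $p>2n-1$ is open \cite{VM98}. An open map with $\mathcal N=1$ almost everywhere is injective. Hence $\Psi$ is a homeomorphism.

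Finally, in dimension $2n$ the inverse of a $W^{1,2n-1}_{\rm loc}$ homeomorphism of finite distortion lies in $W^{1,1}_{\rm loc}$ \cite[Chapter 5]{HK14}. Locally we have $|D\Psi^{-1}|\circ\Psi\le C|D\Psi|^{2n-1}$. Integrating powers of this inequality against $j$ gives $\Psi^{-1}\in W^{1,\infty-}$.
\end{proof}

Thus $\gamma\mapsto\dot\gamma_0$ identifies $\Gamma$ with the unit sphere bundle of $X$. Let $\lambda$ be the normalized Liouville measure on it, and put
\[
\vartheta=\rho^{n-1}/j=|\det B|^{-1}.
\]
Polar coordinates in the fibres of $T^*X$ give, for $\phi\ge0$,
\begin{equation}\label{polar}
\int_\Omega\phi\,d\vol^2=|\Sp^{n-1}|\vol(X)\int_\Gamma\int_0^\pi(\phi\,\vartheta)(\gamma_0,\gamma_r)\,dr\,d\lambda(\gamma).
\end{equation}

\begin{corollary}\label{liouville}
Almost everywhere, $\vartheta(x,y)=\vartheta(y,x)=\vartheta(\sigma x,y)$. The measure $\lambda$ is invariant under shifts.
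\end{corollary}

\begin{proof}
The first identity is clear. The second follows from $\rho(\sigma x,y)=\pi-\rho(x,y)$, because the isometry $\sigma$ has an orthogonal differential almost everywhere.

Let $(R_r\gamma)_t=\gamma_{r-t}$. By the symmetry of $\vartheta$ and \eqref{polar}, the map $(\gamma,r)\mapsto(R_r\gamma,r)$ preserves $\lambda\otimes dr$. So $R_r$ preserves $\lambda$ for almost every $r$, and by continuity for all $r\in[0,\pi]$. These reflections generate all shifts.
\end{proof}

\section{The Lower Volume Bound}

\subsection{A Ptolemy Inequality}

Call $(x,y)\in\Omega$ \emph{regular} if $d\rho$ is differentiable at $(x,y)$ and $\det B_{xy}\ne0$. Almost every pair is regular. At a regular pair, $\rho$ has a second order Taylor expansion.

\begin{lemma}\label{three}
Let $y$ be an interior point of a segment $\gamma$ from $x$ to $z$ of length less than $\pi$. Suppose that $(x,y)$, $(y,z)$ and $(x,z)$ are regular. Let $H$ be the Hessian of $\rho(x,\cdot)+\rho(\cdot,z)$ at its critical point $y$, restricted to the normal space of $\gamma$. Then $H$ is positive definite and
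\[
\det H=\frac{\vartheta(x,z)}{\vartheta(x,y)\,\vartheta(y,z)}.
\]
\end{lemma}

\begin{proof}
Choose charts centred at $x,y,z$. For vectors $a,b,c$ normal to $\gamma$ at these points, put
\[
E(a,b,c)=\rho(x+a,y+b)+\rho(y+b,z+c)-\rho(x+a,z+c).
\]
Then $E\ge0$ and $E(0,0,0)=0$. Hence $E=\frac12P+o(|a|^2+|b|^2+|c|^2)$ with a nonnegative quadratic form
\[
P(a,b,c)=P(a,0,0)+P(0,0,c)+2B_{xz}(a,c)-2B_{xy}(a,b)-2B_{yz}(b,c)+H(b,b).
\]
If $H(b,b)=0$, then $P\ge0$ forces $B_{xy}(\cdot,b)=0$, so $b=0$. Thus $H>0$.

Fix $a$ and $c$. As $\varepsilon\to0$, the segment from $x+\varepsilon a$ to $z+\varepsilon c$ converges to $\gamma$. It therefore crosses the normal hyperplane at a point $y+b_\varepsilon$ with $b_\varepsilon\to0$, and $E(\varepsilon a,b_\varepsilon,\varepsilon c)=0$. Since $H>0$, we get $b_\varepsilon=O(\varepsilon)$. Any limit point $b$ of $b_\varepsilon/\varepsilon$ satisfies $P(a,b,c)=0$.

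So $\min_bP(a,b,c)=0$ for all $a,c$. The part of this minimum which is bilinear in $(a,c)$ must vanish. This says that $B_{xz}=B_{xy}H^{-1}B_{yz}$. Now take determinants.
\end{proof}

\begin{lemma}\label{ptolemy}
For $\lambda$-a.e.\ $\gamma$ and almost all $t_0<t_1<t_2<t_3<t_0+\pi$, the numbers $\varphi_{ik}=\vartheta(\gamma_{t_i},\gamma_{t_k})^{1/(n-1)}$ satisfy
\[
\varphi_{02}\,\varphi_{13}\ \ge\ \varphi_{01}\,\varphi_{23}+\varphi_{03}\,\varphi_{12}.
\]
\end{lemma}

\begin{proof}
By \eqref{polar} and the invariance of $\lambda$, we may assume that all pairs occurring below are regular and satisfy the identities of Corollary \ref{liouville}. Fix a chart at $y=\gamma_{t_0}$. For $i=1,2,3$, let $h_i$ be the coordinate Hessian of $\rho(\cdot,\gamma_{t_i})$ at $y$, restricted to the normal space.

For $1\le i<k\le3$, apply Lemma \ref{three} with $x=\gamma_{t_k-\pi}$ and $z=\gamma_{t_i}$. Since $\rho(x,\cdot)=\pi-\rho(\gamma_{t_k},\cdot)$, we have $H=h_i-h_k$. Hence $h_i-h_k>0$ and
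\[
\det(h_i-h_k)^{1/(n-1)}=\frac{\varphi_{ik}}{\varphi_{0i}\,\varphi_{0k}}.
\]
Apply Minkowski's determinant inequality to $h_1-h_3=(h_1-h_2)+(h_2-h_3)$, and multiply by $\varphi_{01}\varphi_{02}\varphi_{03}$.
\end{proof}

\subsection{Averaging and the Case of Equality}

\begin{proposition}\label{lower}
We have $\vol(X)\ge|\Sp^n|$. If equality holds, then $\vartheta=\sin^{n-1}\rho$ almost everywhere.
\end{proposition}

\begin{proof}
Define
\[
\psi(r)=\frac1{n-1}\int_\Gamma\log\vartheta(\gamma_0,\gamma_r)\,d\lambda(\gamma),\qquad\Phi=e^\psi .
\]
Since $j|\log j|\le2|j-1|+|j-1|^2$, formula \eqref{polar} shows that $\psi\in L^1_{\rm loc}(0,\pi)$. Together with Lemma \ref{blowup}, it gives
\begin{equation}\label{start}
\frac1r\int_r^{2r}|\psi(s)-\log s|\,ds\longrightarrow0\qquad(r\to0).
\end{equation}
By Corollary \ref{liouville}, $\psi(\pi-r)=\psi(r)$ almost everywhere.

Take logarithms in Lemma \ref{ptolemy} and integrate over $\Gamma$. The measure $\lambda$ is invariant and $(s,t)\mapsto\log(e^s+e^t)$ is convex. So for almost all $a,b,c>0$ with $a+b+c<\pi$,
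\begin{equation}\label{averaged}
\Phi(a+b)\,\Phi(b+c)\ge\Phi(a)\,\Phi(c)+\Phi(b)\,\Phi(a+b+c).
\end{equation}
In particular $\psi(a+b)+\psi(b+c)\ge\psi(b)+\psi(a+b+c)$. The mollifications of $\psi$ inherit this inequality and are therefore concave. After a change on a null set, $\psi$ is thus concave, and \eqref{averaged} holds everywhere. Concavity upgrades \eqref{start} to $\Phi(r)/r\to1$ as $r\to0$.

Let $b$ be a point at which $\psi$ is twice differentiable, and let $a=c\to0$ in \eqref{averaged}. This yields $-\psi''(b)\ge\Phi(b)^{-2}$. By concavity, the inequality $-\psi''\ge\Phi^{-2}$ also holds in the sense of distributions.

The function $w=\log\sin-\psi$ tends to $0$ at both ends of $(0,\pi)$. It satisfies $w''\ge\Phi^{-2}-\sin^{-2}$, so it is strictly convex wherever it is positive. Hence $w\le0$. By Jensen's inequality, for almost every $r$,
\[
\int_\Gamma\vartheta(\gamma_0,\gamma_r)\,d\lambda\ \ge\ \Phi(r)^{n-1}\ \ge\ \sin^{n-1}r .
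\]
Now \eqref{polar} with $\phi=1$ gives $\vol(X)\ge|\Sp^{n-1}|\int_0^\pi\sin^{n-1}r\,dr=|\Sp^n|$. If equality holds, then both inequalities above are equalities for almost every $r$. Equality in Jensen's inequality makes $\vartheta(\gamma_0,\gamma_r)$ independent of $\gamma$.
\end{proof}

\begin{proposition}\label{equality}
If $\vol(X)=|\Sp^n|$, then $(X,\dd)$ is isometric to $\Sp^n$.
\end{proposition}

\begin{proof}
By Proposition \ref{lower}, for almost every $x$ the volume has the form $\sin^{n-1}r\,dr\,d\omega$ in polar coordinates at $x$. Let $Z_k(r)$ be the zonal harmonic of degree $k$ on $\Sp^n$, with $Z_1=\cos$. Integration by parts in $r$ shows that $Z_k(\dd(x,\cdot))$ is a weak eigenfunction of $-\Delta_g$ with eigenvalue $k(k+n-1)$. Moreover, under the normalized volume $\mu$ the function $\dd(x,\cdot)$ has the same law $\nu$ as on $\Sp^n$. Both statements extend to all $x$ by continuity.

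Let $V$ be the eigenspace of $-\Delta_g$ for the eigenvalue $n$. It is finite-dimensional and consists of continuous functions. For $e\in V$, the image of $e\mu$ under $\dd(x,\cdot)$ annihilates every $Z_k$ with $k\ne1$. It is therefore a multiple of $\cos\cdot\,\nu$. Evaluating on $[0,\varepsilon]$ and letting $\varepsilon\to0$ shows that the multiple is $e(x)$. Hence
\[
\int\cos\dd(x,y)\,e(y)\,d\mu(y)=\frac{e(x)}{n+1}.
\]
Since $\cos\dd(x,\cdot)\in V$, an orthonormal basis $(e_i)$ of $V$ in $L^2(\mu)$ satisfies
\[
\cos\dd(x,y)=\frac1{n+1}\sum_ie_i(x)\,e_i(y).
\]
Integration over the diagonal gives $\dim V=n+1$. So $(e_i)_i/\sqrt{n+1}$ is a distance preserving map from $X$ to $\Sp^n$. Its image is closed and has full volume, so it is onto.
\end{proof}

\begin{remarks}
\begin{itemize}
\item For smooth metrics, $\vartheta$ is the determinant of a matrix of Jacobi fields, and Proposition \ref{lower} is due to Berger and Kazdan \cite[Appendices D and E]{Bes78}. The use of Minkowski's inequality and of the invariance of $\lambda$ comes from their proof.
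\item The embedding by eigenfunctions in Proposition \ref{equality} is the one used for harmonic manifolds in \cite[Chapter 6]{Bes78}.
\end{itemize}
\end{remarks}

\section{The Volume of an Antipodal Space}

We now carry the argument of Weinstein \cite{Wei74} and Yang \cite{Yan80} over to our setting, in which the circle action on $\Gamma$ need not be differentiable.

\subsection{The Space of Oriented Circles}

Let $\mathcal C$ be the quotient of $\Gamma$ by the shifts, and let $e\in H^2(\mathcal C;\Z)$ be the Euler class of the principal circle bundle $\Gamma\to\mathcal C$.

\begin{lemma}\label{topology}
$\mathcal C$ is a closed orientable topological manifold of dimension $2n-2$, and $|\langle e^{n-1},[\mathcal C]\rangle|\in\{0,2\}$.
\end{lemma}

\begin{proof}
Let $(x,y)\in\Omega$ lie on an oriented circle, and choose small transversal discs $D_x,D_y$ through these points. By \eqref{velocity}, nearby circles are $C^1$-close to the given one, so they cross each disc once. By Lemma \ref{circles}, $D_x\times D_y$ is thus a chart of $\mathcal C$. Since $\Gamma$ is orientable, so is $\mathcal C$.

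The space $\Gamma$ is an $\Sp^{n-1}$-bundle over a homology sphere, with Euler number $1+(-1)^n$. We use the Gysin sequence
\[
H^{i-1}(\Gamma)\to H^{i-2}(\mathcal C)\xrightarrow{\ e\ }H^i(\mathcal C)\to H^i(\Gamma)\to H^{i-1}(\mathcal C).
\]

Let $n$ be even. For $0<i<2n-1$ the only nonzero group $H^i(\Gamma)$ is $H^n(\Gamma)=\Z/2$. By induction, the odd cohomology of $\mathcal C$ vanishes. For even $i$ with $2\le i\le2n-2$, multiplication by $e$ is then bijective, except for $i=n$, where it is injective with image of index $2$. So $e^{n-1}$ is twice a generator.

Let $n=2k+1$. Then $H^i(\Gamma)=0$ for $0<i<2k$, and $H^{2k}(\Gamma)=\Z$ restricts isomorphically to a fibre. The sequence shows that $H^{2k}(\mathcal C)$ is free with a basis $e^k,a$, where $a$ pulls back to a generator. Let $S_x\subset\mathcal C$ be the image of the fibre over $x$, and let $s$ be its Poincar\'e dual. Then $s\cdot e^k=0$ and $s\cdot a=\pm1$. Up to sign, $s$ is therefore the second vector of the dual basis. The intersection form is unimodular of rank two, so $s\cdot s=\pm\,e^k\cdot e^k$.

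For $(x,y)\in\Omega$, the spheres $S_x$ and $S_y$ are homologous. They meet in exactly two points, the two orientations of the circle through $x$ and $y$. In the charts above they appear as $\{x\}\times D_y$ and $D_x\times\{y\}$. Hence $s\cdot s\in\{0,\pm2\}$.
\end{proof}

\subsection{Weinstein's Formula}

By Lemma \ref{circles}, a function on $\Gamma$ can be regarded as a function on $\Omega$ which does not depend on $r$.

\begin{lemma}\label{equivariant}
There is a continuous map $U:\Gamma\to\Sp^{2n-1}\subset\C^n$ which is of class $W^{1,\infty-}$ on $\Omega$ and satisfies $U(\gamma_{\cdot+s})=e^{is}U(\gamma)$.
\end{lemma}

\begin{proof}
For a smooth map $u:X\to\C^L$, put $U_u(\gamma)=\int_0^{2\pi}e^{-it}u(\gamma_t)\,dt$. This map is continuous and equivariant. Each great circle is embedded and $\Gamma$ is compact. So we can choose $L\ge n$ and $u$ such that $U_u$ has no zeros.

To see that $U_u\in W^{1,\infty-}(\Omega)$, let $(x,y)=(\gamma_0,\gamma_r)$. For $0<|t|<\pi$ we have
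\[
(x,\gamma_t)=\Psi^{-1}(x,-t\,d_x\rho),\qquad(y,\gamma_{r+t})=\Psi^{-1}(y,t\,d_y\rho).
\]
The map $(x,y,t)\mapsto(x,-t\,d_x\rho)$ is of class $W^{1,\infty-}$. Since $j\ge c$, it pushes the volume on any compact set forward to a measure of bounded density on $Q$. Its composition with $\Psi^{-1}$ is therefore of class $W^{1,\infty-}$, as one sees by smooth approximation of $\Psi^{-1}$. The same applies to the second formula. The two formulas together cover the whole circle. So $\gamma_t$ is a $W^{1,\infty-}$ function of $(x,y,t)$, and we may integrate in $t$.

The set $\C\cdot U_u(\Gamma)$ consists of $0$ and the image of $\Omega$ under $\tan(\rho/2)\,U_u$. This map is locally H\"older continuous with every exponent less than $1$. So the set has Hausdorff dimension at most $2n$. If $L>n$, some complex line meets it only in $0$. Projecting $u$ along that line lowers $L$ by one and keeps $U_u$ free of zeros. We arrive at $L=n$ and put $U=U_u/|U_u|$.
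\end{proof}

\begin{proposition}\label{volume}
$\vol(X)=|\Sp^n|$.
\end{proposition}

\begin{proof}
On $\Omega$ consider the $1$-form $\alpha=-d_x\rho$ and the continuous vector field $Y=(-\nabla_x\rho,\nabla_y\rho)$. By \eqref{velocity}, $Y$ is the velocity field of the shift. We have $\alpha(Y)=1$ and $d\rho(Y)=0$. Also $\iota_Yd\alpha=0$ almost everywhere, because $B$ annihilates $\dot\gamma$.

Let $\beta_0=\sum(p_i\,dq_i-q_i\,dp_i)$ be the standard contact form on $\Sp^{2n-1}$, and put $\beta=U^*\beta_0$. By equivariance, $dU(Y)=iU$ wherever $U$ is differentiable. Hence $\beta(Y)=1$ and $\iota_Yd\beta=0$ almost everywhere.

Choose $\chi\in C_c^\infty(0,\pi)$ with integral $1$, and put
\[
I(\eta)=\int_\Omega\chi(\rho)\,d\rho\wedge\eta\wedge(d\eta)^{n-1}.
\]
With $\Sigma=\sum_{i=0}^{n-2}(d\alpha)^i\wedge(d\beta)^{n-2-i}$ we have
\[
\alpha\wedge(d\alpha)^{n-1}-\beta\wedge(d\beta)^{n-1}
=(\alpha-\beta)\wedge\big((d\alpha)^{n-1}+d\beta\wedge\Sigma\big)-d\big(\beta\wedge(\alpha-\beta)\wedge\Sigma\big).
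\]
The product of $d\rho$ with the first term on the right is a form of top degree annihilated by $\iota_Y$, so it vanishes. The second term contributes nothing to the integral, by Stokes' theorem. Thus $I(\alpha)=I(\beta)$.

The form $\rho\alpha$ is the pull back of the canonical form $\xi\,dx$ under $\Psi$. Also $(d\alpha)^n=0$, since $\iota_Yd\alpha=0$. Hence
\[
n\rho^{n-1}\,d\rho\wedge\alpha\wedge(d\alpha)^{n-1}=\big(d(\rho\alpha)\big)^n=\pm\, n!\,j\vol^2,
\]
with constant sign by Proposition \ref{homeo}. Formula \eqref{polar} gives $|I(\alpha)|=n!\,\omega_n\vol(X)$.

On the other hand, $\beta_0\wedge(d\beta_0)^{n-1}$ has integral $(2\pi)^n$. The degree formula for the proper map $(\rho,U):\Omega\to(0,\pi)\times\Sp^{2n-1}$ gives $|I(\beta)|=(2\pi)^n|\deg U|$. The map $U$ is a map of circle bundles covering a map $\mathcal C\to\C P^{n-1}$, so $|\deg U|=|\langle e^{n-1},[\mathcal C]\rangle|$. This number is not zero, because $I(\alpha)\ne0$. By Lemma \ref{topology} it equals $2$. Therefore
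\begin{equation}\label{weinstein}
n!\,\omega_n\vol(X)=2(2\pi)^n=n!\,\omega_n|\Sp^n|.
\end{equation}
\end{proof}

\section{Rigidity and Stability}

\subsection{Rigidity}

\begin{theorem}\label{main}
Let $K\in\R$ and $N<\infty$. Every antipodal $\RCD(K,N)$ space is isometric, as a metric space, to a round sphere of dimension at most $N$.
\end{theorem}

\begin{proof}
Rescale to diameter $\pi$. If $n=1$, the space is a circle. If $n\ge2$, combine Propositions \ref{volume} and \ref{equality}.
\end{proof}

The measure is not determined, since the sphere with any smooth positive density is an $\RCD(K,N)$ space for suitable $K$ and $N$.

\begin{corollary}\label{growth}
\begin{enumerate}
\item The mean distance of a balanced $\RCD(K,N)$ space is at least half its diameter. Equality holds only for round spheres with their normalized volume.
\item An $\RCD(K,N)$ space with the volume growth of $\Sp^n$ is isomorphic to $\Sp^n$.
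\item Let $\kappa>0$, and let $M$ be a complete connected Riemannian manifold. Suppose that every ball in $M$ has the same volume as a ball of equal radius in the $n$-sphere of curvature $\kappa$. Then $M$ is isometric to that sphere.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Lemma \ref{balanced} and Theorem \ref{main}. Part (ii) is a special case, since the volume growth determines the radius and the dimension of a sphere. In (iii) the total volume is finite and the normalized space is balanced. So $M$ is compact, and hence an $\RCD(K,N)$ space for some $K$ and $N$.
\end{proof}

\subsection{Stability}

Let $v^\star$ be the volume growth of $\Sp^n$. Fix a positive weight $\eta$ on $(0,\infty)$ with $\int(r+r^4)\,\eta_r\,dr<\infty$. The functional of \cite[Section 8.2]{St12} is
\[
\F(X)=\frac12\int_X\int_0^\infty\Big(\int_0^r\big(\m(B_t(x))-v_t^\star\big)\,dt\Big)^2\eta_r\,dr\,d\m(x).
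\]
It is continuous for the $L^2$-distortion distance $\DD$, and its zeros are the spaces with volume growth $v^\star$ \cite[Remark 8.2 and Theorem 8.15]{St12}.

\begin{theorem}\label{stable}
Given $K,N,n,\eta$ and $\varepsilon>0$, there is $\delta>0$ such that the following holds for every $\RCD(K,N)$ mm-space $X$.
\begin{enumerate}
\item Suppose that each $x$ has a point $x'$ with $|\dd(x,y)+\dd(y,x')-\pi|\le\delta$ for all $y$. Then $d_{GH}(X,\Sp^k)<\varepsilon$ for some $1\le k\le N$.
\item If $\F(X)\le\delta$, then $d_{GH}(X,\Sp^n)<\varepsilon$ and $\DD(X,\Sp^n)<\varepsilon$.
\end{enumerate}
Let $X$ be a closed Riemannian $n$-manifold with $\Ric\ge K$. For small $\delta$, the hypothesis of (ii) makes $X$ diffeomorphic to $\Sp^n$. So does the hypothesis of (i), if $\delta$ may also depend on a positive lower bound for the volume.
\end{theorem}

\begin{proof}
Let $X_i$ satisfy one of the hypotheses with $\delta_i\to0$. It suffices to show that a subsequence converges to a sphere as claimed. We use the compactness of pointed $\RCD(K,N)$ spaces under measured Gromov--Hausdorff convergence \cite{St06,GMS15}.

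(i) The diameters are bounded, so a subsequence converges. The limit is antipodal of diameter $\pi$, and Theorem \ref{main} applies.

(ii) Choose $x_i\in X_i$ at which the inner integral in $\F$ tends to $0$. The convex $1$-Lipschitz functions $r\mapsto\int_0^r\m_i(B_t(x_i))\,dt$ then converge to $r\mapsto\int_0^rv^\star_t\,dt$. Hence $\m_i(B_r(x_i))\to v_r^\star$ for every $r$.

A subsequence of $(X_i,x_i)$ converges to a pointed $\RCD(K,N)$ space $(X,x)$ of full support with $\m(B_r(x))=v_r^\star$. In particular $X$ is compact and has mass $1$. The spaces $X_i$ are geodesic, so their diameters are eventually bounded. The convergence is thus measured Gromov--Hausdorff convergence, and it also holds in $\DD$ \cite[Corollary 2.10]{St12}. So $\F(X)=0$, and $X=\Sp^n$ by Corollary \ref{growth}.

Under a lower volume bound, a limit of $n$-manifolds has dimension $n$, so $k=n$ in (i). Finally, closed $n$-manifolds with $\Ric\ge K$ which converge to $\Sp^n$ are eventually diffeomorphic to it \cite[Theorem A.1.12]{CC97}.
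\end{proof}

\section{Beyond Riemannian Spaces}

\subsection{Smooth Finsler Metrics}

\begin{theorem}\label{finsler}
Let $M$ be a closed manifold with a smooth, reversible, strongly convex Finsler metric and a probability measure $\m$. If $(M,\dd,\m)$ has the volume growth of $\Sp^n$, $n\ge2$, then it is isomorphic to $\Sp^n$.
\end{theorem}

\begin{proof}
Let $\mu$ be the Busemann--Hausdorff volume and $k=\dim M$. Then $\mu(B_r(x))=(1+o(1))\,\omega_kr^k$, uniformly in $x$. The identity $\int\mu(B_r(x))\,d\m(x)=\int\m(B_r(y))\,d\mu(y)$ gives $k=n$ and $\mu(M)=|\Sp^n|$.

By Lemma \ref{balanced}, $M$ is antipodal. Its geodesics do not branch, so Lemma \ref{circles} holds and every geodesic is a great circle. The function $\rho$ is smooth on $\Omega$, and $\Psi$ is a diffeomorphism. The arguments of Section 4 apply, with $Y$ the generator of the shift. By definition of the Holmes--Thompson volume, $|I(\alpha)|=n!\,\omega_n\vol_{HT}(M)$. Thus \eqref{weinstein} gives $\vol_{HT}(M)=|\Sp^n|=\mu(M)$.

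By the Blaschke--Santal\'o inequality, the Holmes--Thompson density is at most the Busemann--Hausdorff density, with equality only where the unit ball is an ellipsoid (see \cite{Dur98}). Hence the metric is Riemannian. It is round by Theorem \ref{main}, and Lemma \ref{balanced}\,(ii) identifies $\m$.
\end{proof}

\subsection{Other Spaces with Spherical Volume Growth}

\begin{theorem}\label{example}
For every $n\ge3$ there is a geodesic mm-space with the volume growth of $\Sp^n$ which is not homeomorphic to a sphere. For odd $n$ it can be chosen homogeneous and $\CD(0,n)$.
\end{theorem}

\begin{proof}
Let $n=2k+1$. Equip $X=\Sp^k\times\Sp^{k+1}$ with the product measure and the geodesic distance
\[
\dd\big((x_1,x_2),(y_1,y_2)\big)=\tfrac12\dd_{\Sp^k}(x_1,y_1)+\tfrac12\dd_{\Sp^{k+1}}(x_2,y_2).
\]
This space is homogeneous. On $\Sp^a$, the distance from a fixed point minus $\pi/2$ has density proportional to $\cos^{a-1}$ on $(-\frac\pi2,\frac\pi2)$. By Cauchy's beta integral, its characteristic function is
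\[
\chi_a(\xi)=\frac{\Gamma\big(\frac{a+1}2\big)^2}{\Gamma\big(\frac{a+1+\xi}2\big)\,\Gamma\big(\frac{a+1-\xi}2\big)},
\]
where $\Gamma$ now denotes Euler's function. Apply the duplication formula $\Gamma(z)\Gamma(z+\frac12)=2^{1-2z}\sqrt\pi\,\Gamma(2z)$ with $z=\frac{k+1}2\pm\frac\xi4$. It yields
\[
\chi_k(\xi/2)\,\chi_{k+1}(\xi/2)=\chi_{2k+1}(\xi).
\]
So the distance from a point of $X$ has the same law as on $\Sp^{2k+1}$.

To verify the curvature-dimension condition, consider the smooth Finsler metrics
\[
F_\varepsilon(v_1,v_2)=\tfrac12\sqrt{|v_1|^2+\varepsilon|v_2|^2}+\tfrac12\sqrt{\varepsilon|v_1|^2+|v_2|^2}.
\]
Both $F_\varepsilon$ and the product volume are parallel for the Levi-Civita connection of the Riemannian product. So these are Berwald metrics with vanishing $S$-curvature and nonnegative Ricci curvature, and they satisfy $\CD(0,n)$ \cite{Oht09}. Their distances converge uniformly to $\dd$ as $\varepsilon\to0$. By stability \cite{St06}, $X$ satisfies $\CD(0,n)$.

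For even $n\ge4$, let $X$ be the example of dimension $n-1$. Take its spherical suspension, with distance $\hat\dd$ given by
\[
\cos\hat\dd\big((s,x),(t,y)\big)=\cos s\cos t+\sin s\sin t\cos\dd(x,y)
\]
and with measure proportional to $\sin^{n-1}t\,dt\,d\m$. This is a geodesic space. The volumes of its balls depend on $X$ only through the law of $\dd(x,\cdot)$, so they agree with those of $\Sp^n$. None of these examples has the homology of a sphere.
\end{proof}

The examples are antipodal. Thus Theorem \ref{main} and Corollary \ref{growth}\,(ii) both fail if $\RCD$ is replaced by $\CD$. In dimension one, the volume growth determines the circle among length spaces \cite[Proposition 8.5]{St12}.

\begin{challenge}
\begin{enumerate}
\item Decide whether $\Sp^2$ is the only geodesic mm-space with its volume growth.
\item Prove or disprove Conjecture 8.12\,(II) of \cite{St12} for $\kappa\le0$.
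\end{enumerate}
\end{challenge}

\end{document}
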